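\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}
\newtheorem{App}{Theorem}
\renewcommand{\theApp}{A.\arabic{App}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CC}{\widehat{\mathbb C}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\Wd}{\mathcal W}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Siegel and Cremer Maps with Prescribed Combinatorics]
{Dynamics of Siegel and Cremer Rational Maps with Prescribed Combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}

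\begin{abstract}
We prove Thurston's existence and uniqueness theorem for branched coverings with a cycle of rotation disks of arbitrary irrational rotation number, when the cycle carries one simple critical point and the other critical orbits are finite and avoid it. Several non-resonant cycles are also allowed. The rotation disks are realized as Mother Hedgehogs, so the theorem covers Cremer points as well as Siegel disks. As an application, we classify the corresponding rational maps by postcritically finite ones.
\end{abstract}

\maketitle

\section{Introduction}

Consider an orientation-preserving branched covering $f:S^2\to S^2$ of degree $d\ge2$. If a finite set $Q$ contains the critical values and satisfies $f(Q)\subset Q$, the pair $(f,Q)$ is called a \emph{Thurston map}. It is \emph{combinatorially equivalent} to $(\tilde f,\tilde Q)$ when $\phi\circ f=\tilde f\circ\phi'$ for two orientation-preserving homeomorphisms $\phi,\phi':(S^2,Q)\to(S^2,\tilde Q)$ that are isotopic rel $Q$. By Thurston's theorem \cite{DH}, apart from one exceptional family, a Thurston map is equivalent to a rational map exactly when it has no Thurston obstruction, and this rational map is unique up to M\"obius conjugacy.

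The theorem has been extended to maps with attracting cycles \cite{CT1,ZJ} and with parabolic cycles \cite{CT2}. For irrationally neutral cycles the basic result is due to Zhang \cite{Z1}, who treated a fixed Siegel disk of bounded type. Related results for bounded type are the matings of Yampolsky and Zakeri \cite{YZ}, Wang's theorem on Herman rings \cite{W} and Lim's rigidity theorem \cite{L}. For polynomials, trans-quasiconformal surgery reaches almost every rotation number \cite{PZ,Z3}. These methods produce Siegel disks with critical points on the boundary, so they cannot reach all rotation numbers. For a Baire generic rotation number there is no Siegel disk at all.

The natural substitute for the closed Siegel disk is the \emph{Mother Hedgehog}. This is a non-separating continuum that contains the neutral point and a critical point, and on which the map is a homeomorphism \cite{PM,Ch}. Dudko and Lyubich \cite{DLy} proved that it exists for all neutral quadratic polynomials. Dudko, Luo and R.~Zhang \cite{DLZ} extended this to limits of polynomials with all finite critical points on a bounded type Siegel boundary. Dudko, Luo and Lyubich \cite{DLL} obtained a version of the quadratic bounds for rational maps, in terms of a global quantity that must be controlled separately. Dudko and Luo \cite{DLu} controlled it on the boundaries of hyperbolic components of disjoint type with Sierpi\'nski carpet Julia sets.

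The aim of this paper is a Thurston theorem for a neutral cycle with no arithmetic condition on the rotation number. We assume neither hyperbolicity of the remaining critical orbits nor any topological property of the Julia set.

\begin{definition}\label{marked}
A \emph{marked covering} is a triple $(f,K,P)$. Here $K=K_1\cup\dots\cup K_s$ is a union of $s\ge 1$ disjoint non-separating continua, $P$ is a finite set disjoint from $K$, $s+|P|\ge3$, and
\begin{itemize}
\item[1.] $f$ maps each $K_i$ homeomorphically onto $K_{\sigma(i)}$, for a permutation $\sigma$;
\item[2.] each cycle of continua contains exactly one critical point, which is simple;
\item[3.] $f(P)\subset P$, and all other critical points are mapped into $P$.
\end{itemize}
\end{definition}

The inequality $s+|P|\ge 3$ is a normalization. It can fail only in degree two, and then one marks a further periodic orbit. We write $k$ for the number of cycles of $\sigma$ and $p_1,\dots,p_k$ for their lengths. A vector $\theta=(\theta_1,\dots,\theta_k)\in(\R/\Z)^k$ is \emph{admissible} if every $\theta_a$ is irrational and
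\begin{equation}\label{nonres}
\operatorname{lcm}(p_a,p_b)\Big(\frac{\theta_a}{p_a}+\frac{\theta_b}{p_b}\Big)\notin\Z\qquad\text{whenever }a\ne b .
\end{equation}
In particular, \emph{for one cycle every irrational number is admissible}.

\begin{definition}
The class $R_\theta^{top}$ consists of the marked coverings for which every $K_i$ is a closed Jordan disk and the first return map of the $a$-th cycle is conjugate, preserving orientation, to the rigid rotation by $\theta_a$. The $K_i$ are called the \emph{rotation disks}.
\end{definition}

\begin{definition}\label{geom}
The class $R_\theta^{geom}$ consists of the marked coverings $(g,K,P)$ such that
\begin{itemize}
\item[1.] $g$ is a rational map;
\item[2.] there are points $z_i\in K_i$ with $g(z_i)=z_{\sigma(i)}$, and the $a$-th cycle of these points has multiplier $e^{2\pi i\theta_a}$;
\item[3.] $\partial K$ lies in the closure of the forward orbits of the critical points in $K$.
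\end{itemize}
The $K_i$ are called the \emph{Mother Hedgehogs} of $g$.
\end{definition}

A hedgehog need not be a disk, so we compare marked coverings outside $K$. Choose points $z_i\in K_i$ and disjoint closed Jordan disks $B_i\subset S^2\setminus P$ with $K_i\subset\operatorname{int}B_i$. On each component of $f^{-1}(B_j)$, replace $f$ by a branched covering onto $B_j$ that has the same boundary values, is branched at most over $z_j$, and sends $z_i$ to $z_j$ if the component contains $K_i$. The result is a Thurston map $\bar f$ with marked set $P\cup\{z_1,\dots,z_s\}$. We call it the \emph{collapse} of $f$. An obstruction of $\bar f$ is called a \emph{Thurston obstruction of $f$ outside $K$}.

\begin{definition}
A map $g\in R_\theta^{geom}$ \emph{realizes} $f\in R_\theta^{top}$ if $\bar f$ and $\bar g$ are combinatorially equivalent by an equivalence that respects the indices $i$.
\end{definition}

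For a fixed disk of bounded type this agrees with the definition in \cite{Z1}; see Remark~\ref{agree}. Our main theorem is proved in Section 2.

\begin{TA}
Let $\theta$ be admissible. A map $f\in R_\theta^{top}$ is realized by a rational map in $R_\theta^{geom}$ if and only if it has no Thurston obstruction outside the rotation disks.
\end{TA}

Some condition like \eqref{nonres} is needed when there are several cycles (Remark~\ref{sharp}). Theorem A does not contain the theorem of \cite{Z1}. There the rotation number is of bounded type, but several critical points may lie on the disk and other critical orbits may land in it. We do not prove that version for all rotation numbers, because the local estimate that we take from \cite{DLL} concerns one simple critical point.

Here is the plan of the proof. A counting argument, modeled on \cite[\S4.5]{Z1}, realizes $\bar f$ for a dense set of bounded type vectors (\S2.2). We then let these vectors tend to $\theta$. The main step is to exclude wide families of arcs joining the Siegel disks (\S2.3). If a wide family avoided the preimages of the disks for a long time, the irrational rotation would force its images to cross. So almost every arc is cut by a preimage. The series law then shows that the total width is at most half of itself, up to a small error. Arguments of this kind go back to Kahn \cite{K} and were used for Siegel disks in \cite{DLu}. The crossing of rotated curves, which here replaces the carpet hypothesis, appears for closed geodesics in \cite[\S2.3]{Z1}. Once the arcs are controlled, the maps converge (\S2.4) and the Siegel disks give rise to Mother Hedgehogs (\S2.5).

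The second theorem is proved in Section 3.

\begin{TB}
The rational map in Theorem A is unique up to M\"obius conjugacy. For a fixed collapse, it depends continuously on the admissible vector $\theta$.
\end{TB}

In \cite{Z1} rigidity is deduced from the fact that the Julia set has zero area. This fails for general $\theta$ \cite{BC}. We use instead that only finitely many maps have the given critical relations and multipliers, and that each of them is a limit of bounded type maps. The same argument gives the following application, proved in Section 4.

\begin{TC}
Let $g$ be a rational map with $k$ cycles whose multipliers are $e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_k}$, where $\theta$ is admissible. Suppose that all but $k$ of the critical points, counted with multiplicity, have finite orbits that avoid these cycles. Then the cycles lie in Mother Hedgehogs, and $g\in R_\theta^{geom}$.

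Collapsing is a bijection from these maps onto the postcritically finite rational maps with $k$ cycles of the same periods, each of which contains one simple critical point and meets no other critical orbit. On both sides the maps are taken with their marked points and up to M\"obius conjugacy.
\end{TC}

The results quoted from the literature are collected in Section 5 as Theorems \ref{thurston}--\ref{equi}, together with four elementary facts (W1)--(W4) on extremal width.

\section{Realizing Neutral Cycles with Prescribed Combinatorics}

\subsection{Collapsed Maps and the Parameter Space}

Let $(f,K,P)$ be a marked covering. The continua $K_i$ and the points of $P$ are called \emph{pieces}. We put $X=S^2\setminus(K\cup P)$. Then $f^{-1}(X)\subset X$, and $f:f^{-1}(X)\to X$ is a covering. A simple closed curve in $X$ is \emph{essential} if there are at least two pieces on each side of it. Every piece contains at most one critical value, which gives the following fact.

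\begin{itemize}
\item[$(*)$] If a closed Jordan disk $B$ contains one piece in its interior and misses the others, then each component of $f^{-1}(B)$ is a Jordan disk. It contains exactly one component of $f^{-1}(K\cup P)$ and at most one piece.
\end{itemize}

In the same way, by induction on $N$, each component of $f^{-N}(K)$ is non-separating and contains at most one piece. By $(*)$ the collapse is defined. By Alexander's trick its class does not change when the disks $B_i$ shrink, so the class is independent of all choices. The Thurston matrix of a multicurve of essential curves is the same for $f$ and for $\bar f$.

\begin{lemma}\label{unobs}
If $g\in R_\theta^{geom}$, then $\bar g$ has no Thurston obstruction.
\end{lemma}

\begin{proof}
The boundary of a rotation domain lies in the postcritical set, hence in $K\cup P$. So a rotation domain that meets the connected set $X$ contains it. This is impossible, since $g$ is not injective on $X$. Also $g$ is not a Latt\`es map. Now apply Theorem~\ref{mcm} to $K\cup P$.
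\end{proof}

Fix the degree $d$, a finite set $Q=Q_0\sqcup\{1,\dots,s\}$ with three distinguished elements, and a map $F:Q\to Q$ that sends $Q_0$ into itself and equals $\sigma$ on $\{1,\dots,s\}$. Let $\V$ be the set of pairs $(g,\mu)$ such that
\begin{itemize}
\item[1.] $g$ is a rational map of degree $d$;
\item[2.] $\mu:Q\to\CC$ is injective, sends the distinguished elements to $0,1,\infty$, and satisfies $g\circ\mu=\mu\circ F$;
\item[3.] exactly $k$ critical points, counted with multiplicity, are not mapped into $P=\mu(Q_0)$.
\end{itemize}
These $k$ critical points are called \emph{free}. The set $\V$ is constructible in the sense of algebraic geometry. We write $z_i=\mu(i)$ and usually omit $\mu$. Let $\Lambda:\V\to\mathbb C^k$ record the multipliers of the $k$ cycles of points $z_i$. Put $e(\theta)=(e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_k})$ and
$$\V_\theta=\Lambda^{-1}(e(\theta)),\qquad \mathcal C=\Lambda^{-1}(0).$$
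For a map in $\mathcal C$, each of the $k$ cycles contains exactly one free critical point, so the map is postcritically finite.

\begin{lemma}\label{finite}
Let $\lambda=0$, or let $\lambda=e(\theta)$ with all $\theta_a$ irrational. Then $\Lambda^{-1}(\lambda)$ is finite, and $\Lambda$ maps every neighborhood of a point of this fiber onto a neighborhood of $\lambda$.
\end{lemma}

\begin{proof}
For a map in the fiber, every cycle other than the $k$ given ones is repelling or superattracting. For $\lambda=0$ this holds because the map is postcritically finite. For $\lambda=e(\theta)$ it follows from Theorem~\ref{stable}(1). An infinite fiber would contain an irreducible algebraic curve. Latt\`es maps have only repelling cycles, so by Theorem~\ref{stable}(2) all maps on this curve would be conjugate. But a given map has only finitely many markings. Hence the fiber is finite.

The pairs $(g,\mu)$ depend on $2d-2+|Q|$ parameters. The relation $g\circ\mu=\mu\circ F$ gives $|Q|$ equations. Near a point of $\V$, ask in addition that each critical point over $P$ persist, with its multiplicity, over the same marked point. This gives $2d-2-k$ further conditions. So $\V$ contains an analytic germ of dimension at least $k$ through the point. The point is isolated in its fiber, so the germ has dimension $k$ and $\Lambda$ is finite and open on it.
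\end{proof}

Suppose that $g\in\V_\theta$ belongs to $R_\theta^{geom}$, with hedgehogs $K_i\ni z_i$. By Lemma~\ref{unobs} and Theorem~\ref{thurston}, the collapse $\bar g$ is equivalent, respecting the marking by $Q$, to a unique element of $\mathcal C$. We call this element the \emph{type} $t(g)$. Lemma~\ref{canon}, whose proof uses only Definitions~\ref{marked} and~\ref{geom}, shows that $g$ determines its hedgehogs.

\subsection{Noble Rotation Numbers}

A vector $\theta$ is \emph{noble} if the continued fraction of each $\theta_a$ ends in an infinite string of ones.

\begin{lemma}\label{noble}
Let $\theta$ be noble. Every $g\in\V_\theta$ belongs to $R_\theta^{geom}$, the $K_i$ being the closed Siegel disks centered at the $z_i$. The map $t:\V_\theta\to\mathcal C$ is injective.
\end{lemma}

\begin{proof}
By Theorem~\ref{zhang} the $K_i$ are closed quasidisks, and each of the $k$ cycles has a critical point on its boundary. Such a point has an infinite orbit, so it is free. Hence each cycle contains exactly one critical point, which is simple, and its orbit is dense in the boundary of the cycle. The only preperiodic point in $K_i$ is $z_i$, so $K\cap P=\emptyset$. If two disks $K_i,K_j$ met, minimality of the rotation would give $\partial K_i=\partial K_j$, and an iterate of $g$ would be injective on the sphere. This proves the first assertion.

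Let $g,\tilde g\in\V_\theta$ have the same type. There are conformal maps $\chi_i:K_i\to\tilde K_i$ that conjugate $g$ to $\tilde g$ and match the critical points. Take an equivalence $(\phi,\phi')$ between the collapses. After an isotopy, $\phi$ is quasiconformal, maps $B_i$ onto $\tilde B_i$, and equals $\chi_i$ on $K_i$. It matches the critical values, so $\phi'$ can be redefined inside the disks $g^{-1}(B_j)$ to satisfy $\phi\circ g=\tilde g\circ\phi'$.

Let $D_i$ be the Dehn twist in a thin annulus around $K_i$. Put $e_i=2$ if $K_i$ contains a critical point, and $e_i=1$ otherwise. If $e_i=1$, then $\phi'=\chi_i$ on $K_i$. If $e_i=2$, then either $\phi'=\chi_i$ on $K_i$, or the two maps differ by the deck involution of the double covering. In the second case we replace $\phi$ by $\phi\circ D_{\sigma(i)}$. This changes $\phi'$ by a half twist and brings us to the first case.

Now $\phi=\phi'$ on $K\cup P$, and the two maps are isotopic rel $P\cup\{z_i\}$. So $\phi'$ is isotopic rel $K\cup P$ to $\phi\circ\prod D_i^{n_i}$ for some integers $n_i$. Replace $\phi$ by $\phi\circ\prod D_i^{m_i}$, where $e_i$ divides $m_{\sigma(i)}$. Up to isotopy rel $K\cup P$, this replaces $\phi'$ by $\phi'\circ\prod D_i^{m_{\sigma(i)}/e_i}$. The two new maps are isotopic rel $K\cup P$ if
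$$m_i=n_i+m_{\sigma(i)}/e_i\qquad\text{for all }i.$$
This system has an integer solution. On a cycle with critical index $i_0$, take $m_{\sigma(i_0)}$ to be twice the sum of the $n_i$ over the cycle, and solve backwards.

The pullback argument \cite[Appendix A]{M3} now gives a quasiconformal conjugacy from $g$ to $\tilde g$ that respects the markings. Multiplying its Beltrami coefficient by a parameter in $[0,1]$, we get a path in $\V$ from $g$ to $\tilde g$. The rotation numbers of the Siegel disks are constant along it. The path therefore lies in the finite set $\V_\theta$, and $g=\tilde g$.
\end{proof}

\begin{lemma}\label{count}
The map $t:\V_\theta\to\mathcal C$ is onto for a dense set of noble vectors $\theta$.
\end{lemma}

\begin{proof}
The set of $\lambda\in\mathbb C^k$ with at least $|\mathcal C|$ preimages under $\Lambda$ is constructible. By Lemma~\ref{finite} it contains a neighborhood of $0$. So it contains the complement of a proper algebraic subset $\Sigma$. The set $\Sigma$ meets the unit torus in a closed nowhere dense set. If $\theta$ is noble and $e(\theta)\notin\Sigma$, then $|\V_\theta|\ge|\mathcal C|$, and the injection $t$ is onto.
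\end{proof}

The next three subsections prove the following statement.

\begin{proposition}\label{limit}
Let $\theta$ be admissible, let $\theta_n\to\theta$ be noble vectors, and let $g_n\in\V_{\theta_n}$. Then a subsequence converges to a map $g\in\V_\theta$ that belongs to $R_\theta^{geom}$, and $t(g_n)=t(g)$ along this subsequence.
\end{proposition}

\subsection{No Wide Families of Arcs}

In \S2.3 and \S2.4 we mostly omit the index $n$. Statements are meant for all large $n$, and constants do not depend on $n$.

The covering space of $X$ that corresponds to a loop around $K_i$ is an annulus
$$\pi_i:A_i=\{0<\im w<h_i\}/\Z\longrightarrow X .$$
The map $\pi_i$ extends to a homeomorphism $\R/\Z\to\partial K_i$. It is injective on the lower half $\{\im w<h_i/2\}$, whose image we call the \emph{funnel} of $K_i$. Put $W_i=1/h_i$. An interval $I\subset\partial K_i$ has two lengths. The \emph{angular length} $|I|$ is measured in the linearizing coordinate, with total length $1$. The \emph{harmonic length} $\|I\|$ is the length of $\pi_i^{-1}(I)\subset\R/\Z$.

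Let $G$ be the first return map of $K_i$, and let $q_0<q_1<\cdots$ be its closest return times on $\partial K_i$. Let $\ell_m$ be the angular distance between $x$ and $G^{q_m}(x)$. An interval of angular length $\ell_m$ is said to have \emph{level} $m$. Since $\theta_a$ is irrational, each $\ell_m$ has a positive limit as $n\to\infty$.

Normalize $\pi_i$ so that $\pi_i(0)$ is the critical value of $G$ on $\partial K_i$. The component $T$ of $G^{-1}(K_i)$ that contains $K_i$ consists of $K_i$ and one more disk, attached at a simple critical point. Lifting $\pi_i$ first by $G$ and then by $\pi_i$, we get a holomorphic self-map $\iota$ of the strip $\{0<\im w<h_i\}$ with
\begin{equation}\label{iota}
G\circ\pi_i\circ\iota=\pi_i,\qquad \iota(w+2)=\iota(w)+1 .
\end{equation}
We choose the lift so that $\pi_i\circ\iota$ sends $[0,1]$ to $\partial K_i$ and $[1,2]$ to the boundary of the other disk. On $(0,1)$ the map $\iota$ is real and represents $(G|\partial K_i)^{-1}$.

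\begin{lemma}\label{lengths}
\begin{itemize}
\item[(1)] For each $\epsilon>0$ there is $\delta>0$ such that, if $|I|\le\delta$, the curves that start in $I$ and cross $A_i$ have width at most $\epsilon W_i+C$.
\item[(2)] For each $\delta>0$ there is $\eta\in(0,1)$ such that $|I|\ge\delta$ implies $\|I\|\ge\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) follows from Theorem~\ref{equi}(a) at a fixed large level.

For (2), fix $m$ with $\ell_m<\delta$. By Theorem~\ref{equi}(b) and (W3), there is a constant $W_*$ such that $W_i\ge W_*$ implies
$$\|I\|\ge \ell_m/C-2/W_i\ge \ell_m/(2C).$$
Suppose that $W_i\le W_*$. The function $u=\im\iota$ is positive, harmonic and $2$-periodic. Since $\iota(w)-w/2$ is periodic and holomorphic, the mean of $u$ on the line $\im w=y$ is $y/2$ plus a constant, and the constant is non-negative. Put $y_0=\min(1,1/(2W_*))$. By Harnack's inequality, $u\ge cy_0$ on the line $\im w=y_0$, where $c\in(0,1)$ depends only on $W_*$. By the minimum principle, $u\ge c\im w$ below this line. Hence $\iota'\ge c$ on $(0,1)$, and so $\|G(I)\|\le\|I\|/c$. A bounded number of forward images of $I$ cover $\partial K_i$. This gives a lower bound for $\|I\|$.
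\end{proof}

An \emph{arc of $X$} is a path with endpoints on $\partial K$ and interior in $X$. It is \emph{peripheral} if it is homotopic in $X\cup\partial K$, with fixed endpoints, to a path in $\partial K$. A non-peripheral arc that starts on $\partial K_i$ lifts to a curve crossing $A_i$. An arc is \emph{$\delta$-short} if its endpoints lie on the same disk at angular distance less than $\delta$. It is \emph{$N$-broken} if its interior meets $g^{-N}(K)$.

\begin{lemma}\label{pulloff}
For each small $\delta>0$ there are $N$ and $C$ such that the arcs of $X$ that are neither $\delta$-short nor $N$-broken form a family of width at most $C$.
\end{lemma}

\begin{proof}
We shall choose a large $N$ and a small $\delta'\le\delta/10$. Divide $\partial K$ into a bounded number of closed intervals of angular length at most $\delta'$. It suffices to bound the width of the family $\Gamma$ of those arcs in the statement that join two given intervals $I\subset\partial K_i$ and $J\subset\partial K_j$. For $r\le N$, the paths of $g^r(\Gamma)$ join $g^r(I)$ to $g^r(J)$ and their interiors avoid $K$. By (W1),
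$$\Wd(g^r(\Gamma))\ge d^{-N}\Wd(\Gamma).$$

Suppose that $i=j$ and $\Gamma\neq\emptyset$. Then $I$ and $J$ are at distance at least $\delta-2\delta'$. There is an $r$, independent of $n$, such that $g^r$ rotates $\partial K_i$ by an angle between $\delta/4$ and $\delta/2$. Take $N\ge r$. The intervals $I,g^r(I),J,g^r(J)$ are disjoint and appear in this cyclic order. By (W2) in $\CC\setminus K_i$ we have $\Wd(\Gamma)\Wd(g^r(\Gamma))\le1$, so $\Wd(\Gamma)\le d^{N/2}$.

Suppose that $i\ne j$, and let $M$ be the least common multiple of the two periods. Orient each circle as the boundary of its Siegel disk. The map $g^M$ rotates the two circles by angles that converge to irrational numbers $\alpha$ and $\beta$. We have $\alpha+\beta\notin\Z$: for different cycles this is \eqref{nonres}, and within one cycle $\alpha=\beta$. The cyclic order of an orbit determines an irrational rotation number. So there are $r_1,r_2,r_3\ge0$ for which the triples $(r_l\alpha)$ and $(-r_l\beta)$ have different cyclic orders. Take $N\ge M\max r_l$. If $\delta'$ is small, the intervals $g^{r_lM}(I)$ are disjoint, so are the intervals $g^{r_lM}(J)$, and the two triples have the \emph{same} cyclic order.

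If $\Wd(\Gamma)>4d^N$, then by (W4) there are three radial segments of the annulus $\CC\setminus(K_i\cup K_j)$ that join $g^{r_lM}(I)$ to $g^{r_lM}(J)$, $l=1,2,3$. These segments are disjoint, so with our orientations the two triples have \emph{opposite} cyclic orders. Hence $\Wd(\Gamma)\le4d^N$.
\end{proof}

\begin{proposition}\label{width}
There is a constant $W_0$ such that $W_i\le W_0$ for all $i$.
\end{proposition}

\begin{proof}
Put $W=\sum_iW_i$. Theorem~\ref{kahn} gives at most $C_0$ disjoint rectangles, foliated by non-peripheral arcs, of total width at least $W/2-C_0$. The \emph{weight} of a set of leaves is its transverse measure, which is at most its extremal width. Fix $\epsilon=1/(16C_0+8)$. Choose $\delta$ by Lemma~\ref{lengths}(1) and then $N$ by Lemma~\ref{pulloff}. We ignore the finitely many leaves through $g^{-N}(P)$ and divide the others into five groups.

\emph{1. The $\delta$-short leaves.} In a rectangle with both bases on $\partial K_i$, the leaves cut off a nested family of intervals of $\partial K_i$. So the endpoints of its $\delta$-short leaves lie in two intervals of angular length at most $\delta$. This group weighs at most $2C_0\epsilon W+C$.

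\emph{2. The other leaves that are not $N$-broken.} They weigh at most $C$ by Lemma~\ref{pulloff}.

\emph{3. The leaves with an endpoint within angular distance $\delta''$ of a critical point of $g^N$.} There are at most $sN$ such critical points on $\partial K$. By Lemma~\ref{lengths}(1), we can fix $\delta''>0$ so that this group weighs at most $\epsilon W+C$.

Each remaining leaf is $N$-broken, and near its endpoints $g^{-N}(K)$ coincides with $K$. So it has two non-overlapping \emph{end segments}. Each runs from an endpoint $x\in\partial K_i$ to the first interior point of the leaf that lies in $g^{-N}(K)$. This point is not in $K$. The image $g^N(\beta)$ of an end segment $\beta$ is an arc of $X$ starting on $\partial K_{i'}$, where $i'=\sigma^N(i)$.

\emph{4. The remaining leaves that have an end segment $\beta$ with $g^N(\beta)$ peripheral.} The arc $g^N(\beta)$ is homotopic to a monotone path in $\partial K_{i'}$. Suppose that this path has angular length less than $\delta''$. Then its lift from $x$ meets no critical point and stays in $\partial K_i$. By homotopy lifting $\beta$ ends in $K_i$, which is false. So, by Lemma~\ref{lengths}(2), the lift of $g^N(\beta)$ to the strip has real endpoints at distance at least $\eta=\eta(\delta'')$. The Euclidean metric on $A_{i'}\cap\{\im w\le1\}$ shows that such arcs have width at most $\eta^{-2}$. By (W1), this group weighs at most $sd^N\eta^{-2}$.

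\emph{5. The leaves for which both end segments have non-peripheral images.} Consider the covering annulus of $g^{-N}(X)$ around the component of $g^{-N}(K)$ that contains $K_i$. It is a finite cover $\{0<\im w<h_{i'}\}/D\Z$ of $A_{i'}$. The part of its lower boundary that corresponds to $\partial K_i$ consists of at most $N$ intervals. Their total length is $1$, whatever $D$ is, because $g^N:\partial K_i\to\partial K_{i'}$ is a bijection. The end segments that start on $\partial K_i$ lift to curves that start in these intervals and cross the annulus. By (W3) they have length at least $1$ in a metric of area at most $W_{i'}+2N$.

Push these metrics down to the sphere as in (W1), and take their maximum over $i$. Since $i\mapsto i'$ is a permutation, the resulting metric has area at most $W+2sN$. Every leaf of the group has length at least $2$ in it. So the group weighs at most $(W+2sN)/4$.

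Adding the five estimates gives
$$\frac W2-C_0\le\frac W4+(2C_0+1)\epsilon W+C=\frac{3W}8+C .$$
Hence $W$ is bounded.
\end{proof}

\subsection{The Compactness of $\{g_n\}$}

Put $X'=g^{-1}(X)$, and let $\mathcal E$ be the set of components of $g^{-1}(K\cup P)$. Their number is bounded. Pulling back the funnels, we see that each $E\in\mathcal E$ is surrounded by an annulus in $X'$ of modulus at least $1/(4W_0)$. This annulus separates $E$ from a continuum $E^*$ that contains all other members of $\mathcal E$. The next lemma follows the method of \cite[\S8]{DH}.

\begin{lemma}\label{curves}
The hyperbolic lengths of the essential simple closed geodesics of $X$ are bounded below.
\end{lemma}

\begin{proof}
For a simple closed geodesic $\gamma$ put $m(\gamma)=\pi/\operatorname{length}(\gamma)$. Disjoint annuli homotopic to $\gamma$ have total modulus at most $m(\gamma)$, and the collar of $\gamma$ has modulus at least $m(\gamma)-1$. Call a closed geodesic \emph{short} if its length is less than $\log(1+\sqrt2)$. A short geodesic covers a simple one, and distinct short simple geodesics are disjoint \cite[\S6]{DH}. So the short essential geodesics form a multicurve $\Gamma$. Let $A$ be its Thurston matrix.

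Let $\gamma\in\Gamma$, and represent its collar as a straight cylinder of circumference $1$. For $E\in\mathcal E$, the heights of the circles that meet $E$ form an interval. The set $E$ contains at most one piece, so $E^*$ has points on both sides of the collar and meets every circle. Hence each circle that meets $E$ crosses the annulus around $E$, and the interval has length at most $4W_0$. Removing all these intervals leaves a bounded number of annuli in $X'$, of total modulus at least $m(\gamma)-C$.

Each of these annuli is homotopic in $X'$ to a simple closed geodesic $\gamma'$ of $X'$, and $\gamma'$ is homotopic to $\gamma$ in $X$. If $\gamma'$ is not short, then $m(\gamma')\le C$. If it is short, then $g$ maps it with some degree $e$ onto a short simple geodesic $\gamma_1$ of $X$, and $m(\gamma')=m(\gamma_1)/e$. By $(*)$ the curve $\gamma_1$ is essential. Therefore the vector $m=(m(\gamma))_{\gamma\in\Gamma}$ satisfies $m\le Am+C$ in each coordinate. There are finitely many possibilities for $A$, and $A$ has spectral radius less than $1$ by Lemma~\ref{unobs}. So $m$ is bounded.
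\end{proof}

\begin{lemma}\label{compact}
The spherical distances between distinct members of $\mathcal E$ are bounded below. A subsequence of $\{g_n\}$ converges to a point of $\V_\theta$.
\end{lemma}

\begin{proof}
The continuum $E^*$ contains two of the points $0,1,\infty$. The annulus around $E$ therefore gives
\begin{equation}\label{sep}
\diam E\le C\dist(E,E')\qquad\text{for all }E'\ne E\text{ in }\mathcal E .
\end{equation}
Suppose that $\dist(E_1,E_2)\to0$ along a subsequence, and take $x\in E_1$. By \eqref{sep} the diameters of $E_1$ and $E_2$ tend to $0$. Also by \eqref{sep}, any other member of $\mathcal E$ at distance $\rho$ from $x$ lies within distance $(C+1)\rho$ of $x$. Since $|\mathcal E|$ is bounded, $X'$ contains a small round annulus about $x$ whose modulus tends to infinity and which has $E_1\cup E_2$ inside. Two of the points $0,1,\infty$ are outside. So $X'$ has an arbitrarily short simple geodesic with at least two members of $\mathcal E$ on each side. By $(*)$ its image is an essential geodesic of $X$, contrary to Lemma~\ref{curves}.

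In particular, the preimages under $g_n$ of $0$, $1$ and $\infty$ stay apart. After passing to a subsequence, the zeros and the poles converge to disjoint sets. Evaluating $g_n$ at a preimage of $1$ shows that the remaining constant factor has a finite non-zero limit. So $g_n$ converges to a map of degree $d$. The markings converge to an injective marking, and the free critical values stay away from $P$. The limit therefore lies in $\V_\theta$.
\end{proof}

\subsection{The Limit Hedgehogs}

We restore the index $n$. From now on $g$, $z_i$ and $P$ refer to the limit, and $G$ is the first return map of $g$ at $z_i$. Passing to a subsequence, let $K_{i,n}$ converge to a continuum $L_i$ in the Hausdorff metric. By Lemma~\ref{compact} the $L_i$ are disjoint from one another and from $P$. We have $g(L_i)=L_{\sigma(i)}$. The set $L_i$ is not a point, because it contains the neutral point $z_i$ and a critical point of $G$.

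Put $h_*=1/(2W_0)$ and $S=\{0<\im w<h_*\}$. The maps $\pi_{i,n}$ are univalent on $S/\Z$, and their images separate two continua of definite size. So we may assume that they converge to a univalent map $\pi_i$. Let $H_i$ be the component of $\CC\setminus\pi_i(S)$ that contains $z_i$. It is a non-separating continuum. By Carath\'eodory's kernel theorem,
$$\partial H_i\subset L_i\subset H_i ,$$
and $\CC\setminus H_i$ is a component of $\CC\setminus L_i$ that contains $P$ and all other $L_j$. Hence the $H_i$ are disjoint from one another and from $P$.

Let $B$ be a thin closed Jordan neighborhood of $H_{\sigma(i)}$. It contains at most one critical value. So the component $B'$ of $g^{-1}(B)$ that contains $L_i$ is a disk, and it misses $P$ and the other $L_j$. Its complement therefore lies in $\CC\setminus H_i$, that is, $H_i\subset B'$. Since $B$ is arbitrary, $g(H_i)\subset H_{\sigma(i)}$. It follows that the only critical points in $\bigcup H_i$ are the free ones, and there is one in each cycle. By Montel's theorem, the interior of $H_i$ lies in the Fatou set.

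Let $\xi_n:\R/\Z\to\R/\Z$ be the change from the angular to the harmonic coordinate on $\partial K_{i,n}$.

\begin{lemma}\label{real}
There are $m_0$ and $C$ such that adjacent intervals $I,I'$ of the same level $m\ge m_0$ satisfy $\|I\|\le C\|I'\|$. A subsequence of $\xi_n$ converges uniformly to a homeomorphism $\xi$, and the same inequality holds for the lengths defined by $\xi$.
\end{lemma}

\begin{proof}
Let $3\ell_m\le1/2$, and let $J$ be the complement of the union of $I$ and its two neighbors of level $m$. By Lemma~\ref{lengths}(2), $\|J\|\ge\eta$. Consider the half-circles in $A_i$ centered at the common endpoint of $I$ and $I'$, with radii between $\|I'\|$ and $\min(\|I\|,\eta,h_*,1/2)$. They join $I$ to $J$. By Theorem~\ref{equi}(a) and Proposition~\ref{width}, their width is bounded. This gives $\|I\|\le C\|I'\|$.

Since $2\ell_{m+2}<\ell_m$, an interval of level $m+2$ lies together with a neighbor in an interval of level $m$. So the largest harmonic length at level $m$ decreases geometrically in $m$, uniformly in $n$. Hence the $\xi_n$ are equicontinuous. Their inverses are equicontinuous by Lemma~\ref{lengths}(2).
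\end{proof}

\begin{lemma}\label{homeo}
The map $g:H_i\to H_{\sigma(i)}$ is a homeomorphism.
\end{lemma}

\begin{proof}
It suffices to prove injectivity. Indeed, $g(H_i)$ is then a non-separating continuum between $L_{\sigma(i)}$ and $H_{\sigma(i)}$, so it equals $H_{\sigma(i)}$. If $H_i$ contains no critical point, then $g$ is univalent on the disk $B'$. So assume that $H_i$ contains a critical point $c$, and omit the index $i$. Let $\tau$ be the deck involution of $g:B'\to B$, and define $c_n,\tau_n$ for $g_n$ in the same way. We suppose that $H\cap\tau(H)$ contains a point $y\ne c$ and derive a contradiction.

Let $\hat K_n\supset K_n$ be the quasidisks of Theorem~\ref{equi}(c). The map $g_n$ is injective on $\hat K_n$. Therefore $c_n\in\partial\hat K_n$ and $\tau_n(K_n)\cap\hat K_n=\{c_n\}$. Along a subsequence we have $\hat K_n=\varphi_n(\overline{\mathbb D})$, where the $\varphi_n$ are quasiconformal homeomorphisms of the sphere that converge to a homeomorphism $\varphi$. The exterior of $\hat K=\varphi(\overline{\mathbb D})$ is connected, misses $L$, and contains $P$ and the other $L_j$. So $H\subset\hat K$. By Hurwitz's theorem $g$ is injective on the interior of $\hat K$.

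If $y$ were interior to $\hat K$, we could find an interior point $x$ near $\tau(y)$ such that $\tau(x)\neq x$ is also interior. This is impossible, so $y\in\partial\hat K\cap H\subset\partial H\subset L$. In the same way $\tau(y)\in L$. Thus both $K_n$ and $\tau_n(K_n)$ contain points tending to $y$.

Fix $r$ much smaller than $\dist(y,c)$. Each circle about $y$ with radius between $o(1)$ and $r$ contains an arc that joins $K_n$ to $\tau_n(K_n)$ outside $T_n=K_n\cup\tau_n(K_n)$. The width of this family of arcs tends to infinity. For small $r$ the arcs lie in the annulus around $T_n$ that is parametrized by $\pi_n\circ\iota_n$ on $S/2\Z$; see \eqref{iota}. In this coordinate they join $[0,1]$ to $[1,2]$. Curves in $S/2\Z$ whose diameters exceed a fixed positive number have bounded width. So we can choose arcs $\alpha_n$ in the family whose diameters in $S/2\Z$ tend to $0$. The endpoint of $\alpha_n$ in $[0,1]$ then tends to $\{0,1\}$. By Lemma~\ref{real}, the corresponding point $a_n\in\partial K_n$ is at harmonic distance $o(1)$ from $c_n$.

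The other endpoint of $\alpha_n$ lies outside $\hat K_n$. Extend $\alpha_n$ from there by the $\varphi_n$-image of an outward radial segment of fixed small length. Let $\alpha_n'$ be the image of such a segment starting at $c_n$. If $r$ and this length are small, the spherical distance between the extended path $\alpha_n$ and $\alpha_n'$ is at least $\dist(y,c)/2$. So the curves joining the two paths have bounded width.

On the other hand, both paths run outside $K_n$, and they start at harmonic distance $o(1)$ from each other. They end in a fixed compact subset of $\CC\setminus H$, so they reach a definite height in the funnel. In the coordinate $\pi_n^{-1}$, every half-circle about $c_n$ with radius between $o(1)$ and a fixed constant therefore meets both paths. The width of these half-circles tends to infinity. This is the contradiction.
\end{proof}

\begin{lemma}\label{boundary}
The boundary $\partial H_i$ lies in the closure of the free critical orbits.
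\end{lemma}

\begin{proof}
Omit the index $i$, and suppose that $x\in\partial H$ is not in this closure. Take a small disk $U$ about $x$ such that the doubled disk $2U$ misses the postcritical set. We shall find inverse branches on $2U$ that do not shrink.

Harmonic measure has full support on $\partial H$. So there are $y_0>0$ and a set $E\subset\R$ of positive measure such that $\pi(u+iy)\in U$ for $u\in E$ and $0<y<y_0$. The homeomorphism $\xi$ gives us angular lengths on $\R$ and a circle map $\kappa$, conjugate to the rotation, which is the limit of the maps $G_n|\partial K_n$. The points $\kappa^j(0)$, $0\le j<q_m$, divide $\R$ into gaps of angular length $\ell_{m-1}$ or $\ell_{m-1}+\ell_m$. Fix a density point of $E$ that is not in the orbit of $0$, and let $J_m$ be the gap that contains it.

As in \eqref{iota}, the branch of $G_n^{-q_m}$ that keeps the corresponding gap in $\partial K_n$ lifts to a self-map of the strip. Reflect it in the gap and let $n\to\infty$. We obtain a holomorphic function $\psi_m$ on the union of $S$, $J_m$ and the mirror image of $S$. It preserves the sign of the imaginary part, equals on $J_m$ the lift of $\kappa^{-q_m}$ that moves points by the angle $\ell_m$, and satisfies
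$$G^{q_m}(\pi(\psi_m(w)))=\pi(w)\qquad\text{whenever }w,\psi_m(w)\in S .$$
Conjugate $\psi_m$ by the affine map that takes $J_m$ to $(0,1)$. By Lemma~\ref{real} the rescaled maps are uniformly bounded on $(0,1)$. They therefore form a normal family on $\mathbb C\setminus(\R\setminus(0,1))$.

We claim that some limit $\psi$ is not constant. Suppose first that the rotation number is of bounded type. Then $J_m\cup\psi_m(J_m)$ is covered by a bounded number of consecutive intervals of level $m+7$. By Lemma~\ref{real}, every interval of that level in this set has harmonic length comparable to $\|J_m\|$. At least ten of them fit into $J_m$. One in the middle stays away from the ends of $J_m$, and its image has definite size. This proves the claim in this case.

Otherwise, let $m$ run through a sequence with $\ell_{m-1}\ge10\ell_m$. Divide $J_m$ into consecutive intervals of level $m$ and a shorter remainder. The map $\psi_m$ moves each of these intervals to an adjacent one. If their rescaled lengths tend to $0$ uniformly, then $\psi$ is the identity. If not, then along a subsequence one of them has definite rescaled length. By Lemma~\ref{real}, so have its first few neighbors on both sides. Among them is an interval that stays away from the ends of $J_m$ and whose image has definite size. The claim follows.

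By the choice of the density point, there are $u_m\in E\cap J_m$ whose rescaled positions tend to $1/2$. Choose $y>0$ with $\psi'(1/2+iy)\ne0$, and put $w_m=u_m+iy\|J_m\|$. Then $\pi(w_m)\in U$ for large $m$. The hyperbolic distance from $w_m$ to $\psi_m(w_m)$ is bounded, and $|\psi_m'(w_m)|$ is bounded below. Let $\Psi_m$ be the branch of $G^{-q_m}$ on $2U$ that sends $\pi(w_m)$ to $\pi(\psi_m(w_m))$. By Koebe's theorem applied to $\pi$, the derivative of $\Psi_m$ at $\pi(w_m)$ is bounded below. The $\Psi_m$ omit the postcritical set, so a subsequence converges to a univalent map $\Psi$. Then $G^{q_m}\to\Psi^{-1}$ on $\Psi(U)$. Hence $\Psi(U)$ lies in the Fatou set. Since the limit function is not constant, $x$ lies in a rotation domain.

As $H$ is closed and $G$-invariant, it contains the invariant curve through $x$. As $H$ does not separate, it contains one side of this curve, and that side lies in the Fatou set. So the rotation domain is a Siegel disk and $H$ contains the inner side. The continuum $H$ also contains a critical point of $G$, which is outside the Siegel disk. It therefore meets, and hence contains, all the larger invariant curves. So $x$ is interior to $H$, a contradiction.
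\end{proof}

\begin{proof}[Proof of Proposition~\ref{limit}]
By Lemmas~\ref{compact}, \ref{homeo} and~\ref{boundary}, the triple $(g,\bigcup H_i,P)$ belongs to $R_\theta^{geom}$. Choose disks $B_i$ around the $H_i$ to define $\bar g$. For large $n$ the same disks can be used to define $\bar g_n$. We have $g_n\to g$, the markings converge, and by Lemma~\ref{compact} distinct preimages of $P_n$ do not collide. So $\bar g_n$ and $\bar g$ differ by pre- and post-composition with homeomorphisms that are close to the identity, up to isotopy inside the preimages of the $B_i$. They are therefore equivalent, and $t(g_n)=t(g)$ for large $n$.
\end{proof}

\subsection{Proof of Theorem A}

The condition is necessary by Lemma~\ref{unobs}. Conversely, suppose that $\bar f$ has no obstruction. Define $\V$ from the degree and the marked set of $\bar f$. By Theorem~\ref{thurston}, $\bar f$ is equivalent to some $R\in\mathcal C$. By Lemma~\ref{count} there are noble vectors $\theta_n\to\theta$ and maps $g_n\in\V_{\theta_n}$ of type $R$. Proposition~\ref{limit} gives a map $g\in R_\theta^{geom}$ of type $R$. It realizes $f$. \qed

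\begin{remark}\label{agree}
If all $\theta_a$ are of bounded type, the hedgehogs are the closed Siegel disks, by Theorem~\ref{zhang} and Lemma~\ref{canon}. The twisting argument in the proof of Lemma~\ref{noble} is topological and applies to $f$ and $g$. It gives an equivalence rel $K\cup P$ that is a linearizing map on each rotation disk. This is a realization in the sense of \cite{Z1}.
\end{remark}

\section{Combinatorial Rigidity of the Maps in $R_\theta^{geom}$}

We first show that a rational map determines its hedgehogs.

\begin{lemma}\label{canon}
Let $g\in\V_\theta$. There is at most one family of continua $K_i\ni z_i$ for which $(g,K,P)\in R_\theta^{geom}$.
\end{lemma}

\begin{proof}
Let $K$ and $K'$ be two such families. Both contain the closure of the free critical orbits, so $\partial K\subset K'$. The boundary of a non-separating continuum is connected. Hence $\partial K_i\subset K_l'$ for some $l$. The connected set $\CC\setminus K_l'$ then lies either inside $K_i$ or outside it. Each of $K_i$ and $K_l'$ contains exactly one of the $|Q|\ge3$ marked points, so the second alternative holds. Thus $K_i\subset K_l'$, and $z_i\in K_l'$ gives $l=i$. By symmetry $K_i=K_i'$.
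\end{proof}

\begin{proposition}\label{bij}
Let $\theta$ be admissible. Every $g\in\V_\theta$ belongs to $R_\theta^{geom}$, and $t:\V_\theta\to\mathcal C$ is a bijection.
\end{proposition}

\begin{proof}
Choose noble vectors $\theta_n\to\theta$. By Lemma~\ref{finite} there are $g_n\in\V_{\theta_n}$ with $g_n\to g$. By Proposition~\ref{limit} we have $g\in R_\theta^{geom}$, and $t(g_n)=t(g)$ along a subsequence.

Let $\tilde g\in\V_\theta$ have the same type as $g$. Approximate it by maps $\tilde g_n\in\V_{\theta_n}$ along this subsequence. Along a further subsequence,
$$t(\tilde g_n)=t(\tilde g)=t(g)=t(g_n).$$
Lemma~\ref{noble} gives $\tilde g_n=g_n$, and so $\tilde g=g$. Finally, $t$ is onto by Lemma~\ref{count} and Proposition~\ref{limit}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Two realizations of $f$, normalized by three marked points, are elements of $\V_\theta$ of the same type $R$. By Proposition~\ref{bij} they coincide. Call this map $g_\theta$.

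Let $\theta^{(n)}\to\theta$ be admissible vectors. By \S2.6, each $g_{\theta^{(n)}}$ is a limit of maps of type $R$ with noble rotation vectors. Choose such a map $g_n$ within distance $1/n$ of $g_{\theta^{(n)}}$, with rotation vector within $1/n$ of $\theta^{(n)}$. By Propositions~\ref{limit} and~\ref{bij}, every subsequence of $\{g_n\}$ has a further subsequence that converges to $g_\theta$. Hence $g_{\theta^{(n)}}\to g_\theta$.
\end{proof}

\section{Rational Maps with One Free Critical Point per Neutral Cycle}

\subsection{Proof of Theorem C}

By Theorem~\ref{stable}(1), the $k$ remaining critical points of $g$ have infinite orbits. Let $P$ be a finite forward invariant set that contains the other critical values and misses the $k$ cycles. Add a repelling cycle to $P$ if there are fewer than three marked points. After a M\"obius conjugation $g$ is a point of $\V_\theta$, for the corresponding data $(d,Q,F)$. The postcritically finite maps in the statement with the same data are the points of $\mathcal C$. Both assertions now follow from Proposition~\ref{bij}. \qed

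\subsection{Quadratic Maps and Maps with $2d-2$ Neutral Cycles}

Let $q$ be a postcritically finite quadratic polynomial, and take $z_1=\infty$. Theorem C gives the following extension of \cite[\S4.5]{Z1} from bounded type to all rotation numbers.

\begin{corollary}
For every irrational $\theta$ and every postcritically finite quadratic polynomial $q$, there is exactly one quadratic rational map, up to conjugacy, that has a fixed Mother Hedgehog of rotation number $\theta$ and collapses to $q$. These are all the quadratic rational maps with a fixed point of multiplier $e^{2\pi i\theta}$ and a finite critical orbit that avoids this fixed point.
\end{corollary}

This map plays the role of the mating of $q$ with $e^{2\pi i\theta}z+z^2$, also when the latter has a Cremer point. Taking $k=2d-2$ instead gives a second consequence.

\begin{corollary}
Fix $2d-2$ periods and an admissible vector $\theta$. Consider the rational maps of degree $d$ with $2d-2$ marked cycles of these periods and with multipliers $e(\theta)$. All these maps have Mother Hedgehogs. Up to conjugacy, they correspond bijectively to the maps with $2d-2$ marked superattracting cycles of the same periods.
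\end{corollary}

\begin{remark}\label{sharp}
Condition \eqref{nonres} cannot be dropped. Take a covering of degree two with two fixed rotation disks of rotation numbers $\theta$ and $-\theta$, and mark a third fixed point. There are only three pieces, so there is no obstruction. For a realization, the holomorphic indices of the two neutral fixed points would add up to $1$. The third fixed point would be simple and would have index $0$, which is impossible. We do not determine which resonant coverings are realized.
\end{remark}

\section{Appendix}

\subsection{Results on rational maps}

Let $Z$ be a closed forward invariant set that contains the critical values of $f$. A \emph{multicurve} $\Gamma$ is a finite family of disjoint, pairwise non-homotopic simple closed curves in $S^2\setminus Z$, each with at least two points of $Z$ on both sides. Its \emph{Thurston matrix} has entries
$$A_{\gamma\gamma_1}=\sum_{\gamma'}\frac1{\deg(f:\gamma'\to\gamma_1)},$$
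where $\gamma'$ runs over the components of $f^{-1}(\gamma_1)$ that are homotopic to $\gamma$. The multicurve is a \emph{Thurston obstruction} if this matrix has spectral radius at least $1$.

\begin{App}[Thurston; \cite{DH}, and \cite{BCT} for marked points]\label{thurston}
A Thurston map with a periodic critical point and at least three marked points is equivalent to a marked rational map if and only if it has no Thurston obstruction. The rational map is unique up to a M\"obius conjugacy that respects the marking.
\end{App}

\begin{App}[McMullen; {\cite[Appendix B]{M2}}, and \cite{CT1} for general $Z$]\label{mcm}
Let $\Gamma$ be a Thurston obstruction of a rational map $g$ relative to $Z$. Then $g$ is a Latt\`es map, or some curve of $\Gamma$ is homotopic in $\CC\setminus Z$ to a curve in a Siegel disk or a Herman ring.
\end{App}

\begin{App}\label{stable}
\emph{(1) (Epstein \cite{E})} The number of cycles of a rational map whose multipliers satisfy $0<|\lambda|\le1$ is at most the number of critical points with infinite orbit.

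\emph{(2) (McMullen \cite{M1})} Consider a family of rational maps over an irreducible quasi-projective curve in which every neutral cycle is persistent. Then all its members are M\"obius conjugate, or all are Latt\`es maps.
\end{App}

\begin{App}[Zhang \cite{Z2}]\label{zhang}
The closure of a bounded type Siegel disk of a rational map is a closed quasidisk, and the boundary of its cycle contains a critical point.
\end{App}

\subsection{Extremal width}

The \emph{width} $\Wd(\Gamma)$ of a family of paths is the infimum of the areas of the conformal metrics in which all paths of $\Gamma$ have length at least $1$.

\begin{itemize}
\item[(W1)] If $\phi$ is holomorphic and not constant, then $\Wd(\phi(\Gamma))\le\Wd(\Gamma)$. To see this, push a metric forward by taking the supremum over each fiber. This does not increase the area or decrease lengths. If $\phi$ has degree $D$, pulling metrics back gives $\Wd(\Gamma)\le D\,\Wd(\phi(\Gamma))$.
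\item[(W2)] Let $I,I',J,J'$ be disjoint boundary arcs of a Jordan domain, in this cyclic order. The widths of the families that join $I$ to $J$ and $I'$ to $J'$ in the domain have product at most $1$.
\item[(W3)] In $\{0<\im w<h\}/D\Z$, take $r$ intervals of total length $l$ on the lower boundary. Put the metric $|dw|/h$ on the points whose real part is within $h$ of these intervals. It has area at most $l/h+2r$. Each path that starts in the intervals and crosses the annulus has length at least $1$.
\item[(W4)] Let $I$ and $J$ be closed intervals on the two boundary circles of a round annulus. If no radial segment joins them, the paths from $I$ to $J$ have width at most $4$. Indeed, each such path meets the radial segment at one of the two endpoints of $I$, and we use the metric of (W3) for these two points.
\end{itemize}

The last two theorems use the notation of \S2.3, for a map $g\in\V_\theta$ with $\theta$ noble.

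\begin{App}[Kahn's canonical foliation {\cite[\S3]{K}}]\label{kahn}
There is a constant $C_0$, depending only on the number of pieces, with the following property. The surface $X$ contains at most $C_0$ disjoint conformal rectangles whose bases lie on $\partial K$, whose vertical leaves are non-peripheral arcs, and whose total width is at least $\frac12\sum_iW_i-C_0$.
\end{App}

This is the thin--thick decomposition of the convex core of $X$. The boundary geodesics have lengths $\pi W_i$, and by the Gauss--Bonnet formula all but a bounded part of this length borders on thin strips. Punctures do not affect the argument.

\begin{App}[Dudko, Luo and Lyubich {\cite[Theorems 1.2, 1.3 and \S2.3]{DLL}}]\label{equi}
There is an absolute constant $C$ such that the following holds for every interval $I\subset\partial K_i$ of level $m$. Here $3I$ is the union of $I$ and its two neighbors of the same level.
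\begin{itemize}
\item[(a)] The paths in $A_i$ that join $I$ to the upper boundary or to the complement of $3I$ in the lower boundary have width at most $C(\ell_mW_i+1)$.
\item[(b)] If $\ell_{m+1}W_i\ge C$, the paths that join $I$ to the upper boundary have width at least $\ell_mW_i/C$.
\item[(c)] If $W_i\le W_0$, then $K_i$ lies in a closed $M$-quasidisk $\hat K_i$ on which the first return map is injective, and an annulus of modulus at least $1/M$ separates $\hat K_i$ from the other pieces. The constant $M$ depends only on $W_0$.
\end{itemize}
\end{App}

We explain how this corresponds to the statements in \cite{DLL}. They concern $\psi^\bullet$-quadratic-like Siegel maps. Such a map is obtained in \cite[\S2.3]{DLL} by inflating the first return map $G$ of $K_i$ relative to the forward invariant set $\Upsilon=K\cup P$. (The condition is written there as $G(\Upsilon)=\Upsilon$, but the construction uses only $G(\Upsilon)\subset\Upsilon$.) The hypothesis is that the component of $G^{-1}(K_i)$ containing $K_i$ has one simple critical point and contains no other piece. This follows from Definition~\ref{marked}. The degeneration $K_F$ of the inflated map is our $W_i$.

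Part (a) is the estimate displayed after Theorem 1.2 of \cite{DLL}, and (b) is case (C) of that theorem. Theorem 1.3 carries both over to the $\psi^\bullet$ setting. Case (C) is stated for the projection of $I$ to a pseudo-Siegel disk, which for intervals of level $m$ changes the width only by bounded multiplicative and additive errors. In (c), $\hat K_i$ is the pseudo-Siegel disk $\widehat Z^{-1}$. It is formed by adding to $K_i$ regions cut off by peripheral geodesics. When $W_i\le W_0$, these regions lie a definite distance below the middle of $A_i$, where $\pi_i$ is univalent. So the quasidisk and an annulus around it project to the sphere.

\end{document}
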